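\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\e}{\epsilon}

\title{A Cubic Obstruction and the Embedding Dimensions of $\RR P^6$ and $\RR P^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\RR P^6$ has no smooth embedding in $\RR^{10}$, and that $\RR P^7$ has a smooth embedding in $\RR^{11}$. Both spaces therefore have embedding dimension $11$, which settles the two smallest open cases of the embedding problem for real projective spaces. The cobordism class of the double points does not obstruct an embedding of $\RR P^6$ in $\RR^{10}$. It does determine the normal bundle, and an embedding with that normal bundle is then excluded by a cubic cobordism invariant of Borromean type.
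\end{abstract}

\noindent\emph{Key words:} projective spaces, embeddings, framed cobordism, cubic obstructions

\section{Introduction}\label{intro}

Let $P^n$ denote real projective space of dimension $n$.

\begin{defn}
The \emph{embedding dimension} $e(n)$ is the least $d$ for which $P^n$ has a smooth embedding in $\RR^d$.
\end{defn}

The problem of computing $e(n)$ goes back to Hopf \cite{hopf}, and Davis \cite{davis} has tabulated its long history. The first five values are $2,4,5,8,9$, where the last lower bound is due to Levine \cite{lev} and Mahowald \cite{mah}. To our knowledge, the best bounds for the next two have been
$$9\leq e(6)\leq 11,\qquad 9\leq e(7)\leq 12.$$
The lower bounds are inherited from $P^5$, and the upper bound for $P^6$ is a case of the theorem of Haefliger and Hirsch \cite{hh}. Rees \cite{rees} constructed a piecewise linear embedding of $P^7$ in $\RR^{11}$. By Haefliger's theorem \cite{hae} this gives a smooth embedding in $\RR^{12}$.

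Haefliger's theorem reduces the embedding problem for an $n$-manifold in $\RR^d$ to a problem about pairs of points when $2d\geq 3n+3$. The pairs $(n,d)=(6,10)$ and $(7,11)$ lie just outside this range, where triples of points begin to matter. The low-dimensional projective spaces for which this happens were singled out by Gonz\'alez and Landweber \cite{gl}. Gonz\'alez \cite{gon} proposed studying them through the higher obstructions of manifold calculus, the first of which was constructed by Munson \cite{mun1}.

We owe the idea of looking for a cubic obstruction in part to Munson's work on link maps \cite{mun2}, which builds on that of Hatcher and Quinn \cite{hq}. There an intersection is recorded as a manifold with a twisted framing, and its cobordism class is a quadratic invariant generalizing the linking number. Where this class vanishes, a cubic cobordism class remains, and it detects the Borromean rings. Our argument for $P^6$ has two loosely analogous steps. The quadratic step determines the normal bundle of a hypothetical embedding, and the cubic step gives a contradiction.

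\begin{thm}\label{nonembedding}
There is no smooth embedding of $P^6$ in $\RR^{10}$.
\end{thm}

\begin{thm}\label{embedding}
There is a smooth embedding of $P^7$ in $\RR^{11}$.
\end{thm}

Since $P^6\subset P^7$, the two theorems together give the following.

\begin{cor}
$e(6)=e(7)=11$.
\end{cor}

Both theorems come from one construction. The space $P^7$ is the frame bundle of a $3$-plane bundle $V$ over $S^4$, so it embeds fibrewise in the unit sphere bundle of $V\oplus V$. This is an embedding of codimension two in a $9$-manifold which is not stably parallelizable. In a twisted cobordism group we can measure exactly what the twisting costs, and the cost is the class $\nu^2$ on the bottom cell of $P^7$. This class is realized after three suspensions, which gives Theorem \ref{embedding}. After two suspensions it is detected by our cubic invariant, which gives Theorem \ref{nonembedding}.

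We construct the cubic invariant directly. We do not use the Taylor tower, and we do not identify our invariant with the obstruction of \cite{mun1}. Several other ingredients are borrowed. The use of the cohomology ring of the complement is due to Massey \cite{mas}. Studying an embedding through the cobordism class of its exterior over a Postnikov stage is in the spirit of Kreck's modified surgery \cite{kreck}. The passage from a desuspension to an embedding is due to Browder \cite{bro}.

Section \ref{cobordism} collects the background on cobordism and double points, and Section \ref{invariant} defines the cubic invariant. Section \ref{seven} contains the main calculation, on $P^7$. Sections \ref{quadratic} and \ref{cubic} are the two steps in the proof of Theorem \ref{nonembedding}, and Section \ref{surgery} proves Theorem \ref{embedding}.

\subsection{Conventions}

Manifolds are smooth, and framings are stable. Cohomology has coefficients in $\FF_2$ unless others are shown. We write $x$ for the generator of $H^1(P^n)$, $L$ for the nontrivial line bundle on $P^n$, $\e^k$ for a trivial bundle, and $\Th(\xi)$ for a Thom space. Throughout,
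$$M=P^7,\qquad N=P^6,\qquad Y=\Sigma^3P^\infty,$$
and $i:S^4\to Y$ is the bottom cell. The groups $\pi_n^s(X)$ are reduced. A closed framed $n$-manifold $Z$ with a map $f:Z\to X$ has a class $[Z,f]\in\pi_n^s(X)$.

The Hopf maps and their suspensions are denoted by $\eta$ and $\nu$. We use the following facts from \cite{toda}. The group $\pi_3^s=\ZZ/24$ is generated by $\nu$, and the image of $\pi_6(S^3)$ in it has index $2$. We have $\pi_5^s=0$, and $\pi_6^s=\ZZ/2$ is generated by $\nu^2$. The composite $\eta\circ\nu:S^9\to S^5$ is null. We also use that the stable $J$-homomorphism is onto in degrees $3$ and $7$, and Liulevicius's computation \cite{liu}
\begin{equation}\label{liul}
\pi_7^s(P^\infty)\cong\ZZ/16\oplus\ZZ/2.
\end{equation}

\section{Cobordism groups and double points}\label{cobordism}

\subsection{Twisted framings}

Let $\zeta$ be a virtual bundle of rank $0$ over $S^4$. Its Thom spectrum is $T(\zeta)=S^0\cup e^4$, with attaching map $\pm J(\zeta)\in\pi_3^s$. The group $\pi_n(T(\zeta)\wedge X_+)$ is the cobordism group of closed $n$-manifolds with a map to $S^4\times X$ and an identification of the stable normal bundle with the pullback of $\zeta$. For a based space $X$ there is an exact sequence
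\begin{equation}\label{twisted}
\pi_{n-3}^s(X)\xrightarrow{\ J(\zeta)\ }\pi_n^s(X)\longrightarrow\pi_n(T(\zeta)\wedge X)\longrightarrow\pi_{n-4}^s(X).
\end{equation}
The last map takes a manifold to its intersection with the fibre over a point of $S^4$.

A framing of $M$ gives duality isomorphisms \cite{ati}, natural in the spectrum $T$,
\begin{equation}\label{duality}
T^0(M)\cong\pi_7(T\wedge M_+),\qquad T^0(N)\cong\pi_7(T\wedge M).
\end{equation}
Here cohomology is unreduced, and the second isomorphism uses that $M$ minus a point deformation retracts to $N$. Restriction from $M$ to $N$ corresponds to the projection $M_+\to M$.

\subsection{The double point invariant}

For a based space $X$, let $D_2X=S^\infty_+\wedge_{\Sigma_2}(X\wedge X)$. The stable James--Hopf map $\Omega^\infty\Sigma^\infty X\to\Omega^\infty\Sigma^\infty D_2X$ induces natural homomorphisms
$$H:\pi_n^s(X)\to\pi_n^s(D_2X).$$
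If $X$ is a Thom space and a class is represented by an immersion, then $H$ takes it to the cobordism class of the double point manifold \cite{ks}. This is the analogue for self-intersections of the linking manifold of \cite{mun2}.

\begin{thm}[Milgram \cite{mil}]\label{ehp}
If $X$ is $(m-1)$-connected, $m\geq 2$, and $n\leq 3m-2$, there is a natural exact sequence
$$\pi_n(X)\xrightarrow{E}\pi_n^s(X)\xrightarrow{H}\pi_n^s(D_2X)\xrightarrow{\Delta}\pi_{n-1}(X)\xrightarrow{E}\pi_{n-1}^s(X).$$
\end{thm}

Since $H$ is induced by a map of spaces, it commutes with precomposition by maps of spheres. The boundary map $\Delta$ satisfies $\Delta(z\circ\Sigma\beta)=\Delta(z)\circ\beta$.

\subsection{Steenrod squares}

The reduced cohomology of $D_2X$ is a module over $H^*(B\Sigma_2)=\FF_2[w]$. A class $y\in H^m(X)$ has an external square $\Gamma y\in H^{2m}(D_2X)$. We write $[y,y']$ for the transfer of $y\otimes y'$, so that $w[y,y']=0$. The total Steenrod square is given by
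\begin{equation}\label{total}
\Sq\,\Gamma y=\sum_k(1+w)^{m-k}\,\Gamma(\Sq^ky)+\sum_{k<l}[\Sq^ky,\Sq^ly];
\end{equation}
see \cite{mil}.

\begin{lem}\label{squares}
Let $y\in H^m(X)$ satisfy $\Sq^ky=0$ for all $k\geq 2$, and put $b=\Sq^1y$.
\begin{enumerate}
\item[(a)] If $m=3$, then $\Sq^4\Gamma y=\Sq^3(w\Gamma y)$.
\item[(b)] If $m=4$, then $\Sq^2(w\Gamma y)=\Sq^1\Gamma b$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{total} and the Cartan formula,
\begin{align*}
\Sq\,\Gamma y&=(1+w)^m\Gamma y+(1+w)^{m-1}\Gamma b+[y,b],\\
\Sq(w\Gamma y)&=w(1+w)^{m+1}\Gamma y+w(1+w)^m\Gamma b.
\end{align*}
For $m=3$, both sides of (a) equal $w^2\Gamma b$. For $m=4$, the left side of (b) is $w\Gamma b$. So is the right side, by \eqref{total}, because $b$ has degree $5$ and $\Sq^1b=0$.
\end{proof}

\section{A cubic invariant}\label{invariant}

\subsection{Construction of the invariant}

\begin{defn}
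Let $K$ be the homotopy fibre of $\Sq^2:K(\ZZ/2,3)\to K(\ZZ/2,5)$. Let $\iota\in H^3(K)$ be the fundamental class, and let $j:S^3\to K$ generate $\pi_3(K)$.
\end{defn}

Thus $K\to K(\ZZ/2,3)$ is a principal fibration with fibre $K_4=K(\ZZ/2,4)$, and a class $y\in H^3(X)$ lifts to a map $X\to K$ exactly when $\Sq^2y=0$.

\begin{prop}\label{chi}
There is a homomorphism $\chi:\pi_9^s(K)\to\ZZ/2$ with $\chi(j\nu^2)=1$.
\end{prop}

\begin{proof}
Let $F$ be the fibre of the map of spectra
$$(\Sq^4,\Sq^3):\Sigma^6H\FF_2\vee\Sigma^7H\FF_2\to\Sigma^{10}H\FF_2.$$
Then $\pi_9(F)=\ZZ/2$. We have $\Sq^2\iota=0$ and $\Sq^3\iota=\Sq^1\Sq^2\iota=0$. By Lemma \ref{squares}(a), the pair $(\Gamma\iota,w\Gamma\iota)$ lifts to a map $\Phi:\Sigma^\infty D_2K\to F$. Define $\chi=\Phi_*\circ H$.

The class $\nu\in\pi_6^s(S^3)$ does not come from $\pi_6(S^3)$. By Theorem \ref{ehp}, $H(\nu)$ is the generator of $\pi_6^s(D_2S^3)=\ZZ/2$, which is the bottom cell. Hence $H(j\nu^2)=g\circ\nu$, where $g:S^6\to D_2K$ satisfies $g^*\Gamma\iota\neq0$. If $\Phi g\nu$ were null, $\Phi g$ would extend over $S^6\cup_\nu e^{10}$. In that complex $H^7=0$ and $\Sq^4$ is nonzero on $H^6$, which contradicts the relation defining $F$.
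\end{proof}

\begin{lem}\label{vanishing}
We have $\pi_5^s(K)=0$ and $\pi_9^s(K\wedge K_4)=0$.
\end{lem}

\begin{proof}
Since $K$ is $2$-connected, $\pi_5^s(K)$ is a quotient of $\pi_5(K)=0$.

The map $\Sigma^\infty K_4\to\Sigma^4H\FF_2$ is $8$-connected, so $\pi_9^s(K\wedge K_4)\cong H_5(K;\FF_2)$. Consider the Serre spectral sequence of $K\to K(\ZZ/2,3)$. The fundamental class $\iota_4$ of the fibre transgresses to $\Sq^2\iota_3$, and $\Sq^1\iota_4$ transgresses to $\Sq^3\iota_3\neq0$. In total degree $5$ there are only the classes $\Sq^2\iota_3$ and $\Sq^1\iota_4$. Hence $H^5(K)=0$.
\end{proof}

\subsection{Example: a Borromean class}

This example explains the word cubic, and is not needed later. The space $K$ is an infinite loop space, so its stable homotopy has a Pontryagin product $*$. The class $j*j\in\pi_6^s(K)$ is nonzero, because its image in $\pi_6^s(K(\ZZ/2,3))$ is the value of Brown's quadratic form \cite{brown} on the sum of the two standard generators of $H^3(S^3\times S^3)$. By Theorem \ref{ehp}, $\pi_6^s(K)$ injects into $\pi_6^s(D_2K)=\ZZ/2$. It follows that $j*j=j\nu$, and so $j*j*j=j\nu^2$.

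Now give $S^3\times S^3\times S^3$ the product of bounding framings, and let $f_1,f_2,f_3$ be the three projections followed by $j$. The sum of any two of these maps is null-cobordant. On $f_1+f_2+f_3$, however, $\chi$ takes the value $1$. It counts the single point where the three dual submanifolds meet, as one counts the triple point of three spanning discs for the Borromean rings.

\section{The fundamental class of $P^7$}\label{seven}

\subsection{A fibrewise embedding}

Dividing the Hopf bundle $S^7\to S^4$ by $\pm1$ gives a principal $SO(3)$-bundle $p:M\to S^4$, with $P^3$ as one of its fibres. By the Leray--Hirsch theorem, $p^*$ is nonzero on $H^4$. We regard $M$ as the bundle of oriented orthonormal frames of the associated $3$-plane bundle $V$. The clutching function of $V$ generates $\pi_3SO(3)$, so it is twice a generator of $\pi_3O$. Therefore $J(V)=\pm2\nu$.

The principal action trivializes the vertical tangent bundle of $p$. Together with the standard framing of $S^4$, this gives a framing of $M$, which we fix.

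\begin{defn}
Let $\alpha=[M,\mathrm{id}]\in\pi_7^s(M)$. Let $\kappa\in\pi_7^s(M)$ be the composite of $\nu^2$ with the inclusion of the bottom cell $S^1\to M$.
\end{defn}

Let $q:N\to S^6$ be the collapse map. It generates the stable cohomotopy group $\pi^6(N)\cong\pi_1^s(M)=\ZZ/2$. So under \eqref{duality}, the classes $1$ and $\nu^2q$ in $\pi^0(N)$ correspond to $\alpha$ and $\kappa$.

Let $W$ be the unit sphere bundle of $V\oplus V$, with projection $\rho:W\to S^4$. Sending a frame $(v_1,v_2,v_3)$ to $(v_1,v_2)/\sqrt2$ embeds $M$ in $W$ as the regular zero set of
$$W\to\RR^2,\qquad (v,v')\mapsto\bigl(|v|^2-|v'|^2,\ \langle v,v'\rangle\bigr).$$
We obtain a collapse map $c_0:W_+\to\Sigma^2M_+$. Let $\delta$ be the connecting map in the cofibre sequence
\begin{equation}\label{cofibre}
W_+\xrightarrow{\rho}S^4_+\longrightarrow\Th(V\oplus V)\xrightarrow{\delta}\Sigma W_+\xrightarrow{\Sigma\rho}\Sigma S^4_+.
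\end{equation}
Then
$$c=\Sigma c_0\circ\delta:\Th(V\oplus V)\to\Sigma^3M_+$$
is the collapse map for the embedding of $M$ in the total space of $V\oplus V$.

Put $T=T(\e^3-V)$ and $T'=T(2(\e^3-V))$. The tautological trivialization of $p^*V$, used once or twice, identifies the Thom spectra of the pulled-back bundles with $M_+$. The maps of Thom spectra covering $p$ therefore define classes
$$t\in T^0(M),\qquad t'\in T'^{\,0}(M).$$

The Spanier--Whitehead dual of $\Th(V\oplus V)$ is $\Sigma^{-10}T'$ \cite{ati}. Hence the stable class of $c$ can be regarded as an element of $\pi_7(T'\wedge M_+)$.

\begin{lem}\label{collapse}
Under \eqref{duality}, the class of $c$ corresponds to $\pm t'$.
\end{lem}

\begin{proof}
Both classes are represented by $M$ with the map $(p,\mathrm{id}):M\to S^4\times M$, so we have only to compare the normal data. Let $T_p$ be the vertical tangent bundle. For $c$, the data come from the isomorphism $T_p\oplus\e^3\cong p^*(V\oplus V)$ given by the embedding. For $t'$, they come from the chosen trivializations of $T_p$ and $p^*V$. The two isomorphisms differ by a map $M\to GL_6(\RR)$. Each is constructed naturally from an oriented Euclidean $3$-space with a frame, and any two such objects are isomorphic. So this map is constant, and it changes the cobordism class by at most a sign.
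\end{proof}

\subsection{Squaring the twisted class}

The $7$-skeleton of $T\wedge T$ is $T\cup_{S^0}T$, and it has a fold map to $T$. A map to $T\wedge T$ from a complex of dimension at most $6$ compresses into this skeleton, uniquely up to homotopy. This has two consequences. First, $T^0(N)$ has a biadditive product, which is compatible on both sides with its structure as a module over $\pi^0(N)$. Second, the map $T'\to T\wedge T$ covering the diagonal of $S^4$ gives a map $\theta:T'\to T$. Restricting $t$ and $t'$ to $N$, we have by construction
\begin{equation}\label{theta}
\theta_*t'=t\cdot t\quad\text{in }T^0(N).
\end{equation}
We use the same symbol for an element of $\pi^0(N)$ and for its image in $T^0(N)$.

\begin{prop}\label{square}
In $T^0(N)$ we have $t\cdot t\equiv1+\nu^2q$ modulo $2\,T^0(N)$.
\end{prop}

\begin{proof}
The map $p$ is constant on $P^2$. Hence $t|_{P^2}$ is the unit of $\pi^0(P^2)$ defined by a change of trivialization $P^2\to O$. The group $[P^2,O]\cong\ZZ/2\oplus\ZZ/2$ is generated by a constant reflection and by the map sending a line to the reflection along it. Both extend over $N$ as maps whose pointwise square is the identity. So there is an $r\in\pi^0(N)$ with $r^2=1$ which agrees with $t$ on $P^2$. Put $y=t-r$. Then
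$$t\cdot t=1+2ry+y\cdot y,$$
and it remains to show that $y\cdot y=\nu^2q$.

The class $y$ factors through a cellular stable map $\bar y:N/P^2\to T$. Let $y_3\in\pi_3^s$ be its restriction to the bottom cell $S^3$, and let $k$ be its degree from the $4$-cell of $N/P^2$ to the $4$-cell of $T$. On $H^4$, the map $t^*$ is nonzero because $p^*$ is, and $r^*$ is zero because $r$ factors through $S^0$. Hence $k$ is odd. Now $P^4/P^2=S^3\cup_2e^4$, and the $4$-cell of $T$ is attached by $\pm2\nu$. Therefore $2y_3=\pm2k\nu$ in $\ZZ/24$, so $y_3$ is an odd multiple of $\nu$.

The diagonal $N\to(N/P^2)\wedge(N/P^2)$ compresses into the $6$-skeleton $S^3\wedge S^3$. The resulting map $N\to S^6$ is nonzero on $H^6$, because $x^3\cdot x^3\neq0$, and so it is homotopic to $q$. It follows that $y\cdot y=y_3^2\,q=\nu^2q$.
\end{proof}

\subsection{The value of the cubic invariant}

The generator of $H^3(\Sigma^2P^\infty)$ is annihilated by $\Sq^2$, so it lifts to a map $\Sigma^2P^\infty\to K$. The same is true with $M$ in place of $P^\infty$.

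\begin{thm}\label{value}
If $\psi:\Sigma^2M\to K$ satisfies $\psi^*\iota\neq0$, then $\chi(\psi_*\alpha)=1$.
\end{thm}

\begin{proof}
Consider the composite
$$W\xrightarrow{c_0}\Sigma^2M_+\to\Sigma^2M\xrightarrow{\psi}K.$$
The projection $\rho$ has fibre $S^5$, so it is $5$-connected, and $\pi_n(K)=0$ for $n\geq5$. By obstruction theory the composite factors through $\rho$ up to homotopy. Since $\Sigma\rho\circ\delta$ is null in \eqref{cofibre}, the composite
$$\Th(V\oplus V)\xrightarrow{c}\Sigma^3M_+\to\Sigma^3M\xrightarrow{\Sigma\psi}\Sigma K$$
is null. In other words, the class of $c$ maps to zero in $\pi_9(T'\wedge K)$.

Apply $\theta$. By Lemma \ref{collapse}, equation \eqref{theta} and Proposition \ref{square}, the image of $\psi_*(\alpha+\kappa)$ in $\pi_9(T\wedge K)$ is divisible by $2$. By \eqref{twisted} and Lemma \ref{vanishing},
$$\pi_9(T\wedge K)\cong\pi_9^s(K)\big/2\nu\cdot\pi_6^s(K).$$
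So $\psi_*(\alpha+\kappa)$ is divisible by $2$ in $\pi_9^s(K)$ itself, and $\chi$ vanishes on it. Finally $\psi_*\kappa=j\nu^2$, on which $\chi$ is nonzero.
\end{proof}

\subsection{Desuspension}

After one more suspension the obstruction disappears.

\begin{prop}\label{desuspend}
The maps $E:\pi_{10}(Y)\to\pi_7^s(P^\infty)$ and $E:\pi_{10}(\Sigma^3M)\to\pi_7^s(M)$ are onto.
\end{prop}

\begin{proof}
We have $\Th(V\oplus V)=S^6\cup_{\pm4\nu}e^{10}$. Let $c_1$ be the composite of $c$ with $\Sigma^3M_+\to Y$. It is nonzero on $H^{10}$, since $c$ has degree one on the top cell. Let $a$ be its restriction to $S^6$. This is the cobordism class of the manifold $P^3$ in which $M$ meets a fibre, and it lies in
$$\pi_6(Y)\cong\pi_6(\Sigma^3P^4)\cong\pi_3^s(P^\infty).$$
In the Atiyah--Hirzebruch spectral sequence for the last group, the terms $H_3(P^\infty;\ZZ)$ and $H_2(P^\infty;\pi_1^s)$ have order $2$, and the remaining term comes from the bottom cell. Hence $4a$ is a multiple of $i\circ\eta^2$.

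Since $\nu:S^9\to S^6$ is a suspension and $\eta\circ\nu:S^9\to S^5$ is null, we obtain
$$a\circ4\nu=(4a)\circ\nu=0\quad\text{in }\pi_9(\Sigma^3P^4).$$
So $a$ has a second extension $c_2:\Th(V\oplus V)\to\Sigma^3P^4\subset Y$, and $c_2$ is zero on $H^{10}$. The difference element of $c_1$ and $c_2$ is a class $\beta\in\pi_{10}(Y)$ with nonzero mod $2$ Hurewicz image.

The image of $\kappa$ in $\pi_7^s(P^\infty)$ is the stable class of $S^{10}\xrightarrow{\nu}S^7\xrightarrow{\nu}S^4\xrightarrow{i}Y$. Its Hurewicz image is zero. It is not divisible by $2$, since a map $\Sigma^2P^\infty\to K$ takes it to $j\nu^2$ and $\chi(j\nu^2)=1$. Thus this class and $E\beta$ are linearly independent modulo $2$. By \eqref{liul} they generate $\pi_7^s(P^\infty)$, which proves the first claim.

By cellular approximation, $\pi_{10}(\Sigma^3M)\to\pi_{10}(Y)$ is onto. The kernel of $\pi_7^s(M)\to\pi_7^s(P^\infty)$ is generated by the attaching map $S^7\to M$ of the $8$-cell, which is in the image of $E$. The second claim follows.
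\end{proof}

\section{Quadratic obstructions}\label{quadratic}

In this section we determine the normal bundle of an embedding of $N$ in $\RR^{10}$, supposing that there is one.

\begin{defn}
A \emph{normal structure} on $N$ is a $4$-plane bundle $\xi$ together with a stable trivialization of $TN\oplus\xi$.
\end{defn}

An embedding in $\RR^{10}$ determines a normal structure. Since $TM|_N=TN\oplus L$, our framing of $M$ makes $\xi_0=L\oplus\e^3$ into a normal structure. Its Thom space is $\Sigma^3M$.

Let $\mu$ be the $4$-plane bundle over $S^6$ with clutching function
$$S^5\xrightarrow{\eta^2}S^3\to SO(4),$$
where the unit quaternions act by left multiplication. It has a unique stable trivialization, because $\pi_5O=\pi_6O=0$. Let $\xi_1$ be the normal structure obtained by pulling back $\xi_0\vee\mu$ along a pinch map $N\to N\vee S^6$.

\begin{lem}\label{two}
Every normal structure on $N$ is isomorphic to $\xi_0$ or to $\xi_1$.
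\end{lem}

\begin{proof}
Isomorphism classes of normal structures are homotopy classes of lifts of the stable normal bundle $N\to BO$ to $BO(4)$. The fibre $O/O(4)$ is $3$-connected. For $n=4,5,6$ we have $\pi_nO=0$, and hence
$$\pi_n(O/O(4))=\ker\bigl(\pi_{n-1}(S^3\times S^3)\to\pi_{n-1}O\bigr),$$
where $S^3\times S^3=\mathrm{Spin}(4)$. Since $\xi_0$ is nonorientable, the generator of $\pi_1N$ acts by interchanging the two factors. So $\pi_4(O/O(4))$ is the sign module $\ZZ^-$, while $\pi_5(O/O(4))$ and $\pi_6(O/O(4))$ are free of rank one over $\FF_2[\pi_1N]$.

The obstructions to a homotopy between a given lift and $\xi_0$ therefore lie in
$$H^4(N;\ZZ^-)=0,\qquad H^5(S^6;\FF_2)=0,\qquad H^6(S^6;\FF_2)=\ZZ/2.$$
The last group is the group of coinvariants of $\pi_6(O/O(4))$. It is generated by the class of $\mu$, which is the difference class of $\xi_1$ and $\xi_0$.
\end{proof}

The Thom space of $\mu$ is $S^4\cup_{J\mu}e^{10}$. Here $J\mu=h\circ\eta^2$, where $h:S^7\to S^4$ has Hopf invariant $\pm1$.

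\begin{lem}\label{jmu}
The class $i\circ J\mu$ is nonzero in $\pi_9(Y)$.
\end{lem}

\begin{proof}
We apply Theorem \ref{ehp} with $m=4$ and $n=10$, to both $S^4$ and $Y$. Since $\pi_5^s=0$, we have $J\mu=\Delta z$ for some $z\in\pi_{10}^s(D_2S^4)$.

Let $g:S^8\to D_2S^4$ be the bottom cell. Then $\Delta g\in\pi_7(S^4)$ is stably trivial, so its Hopf invariant is even. Hence $\Delta(g\eta^2)=\Delta g\circ\eta^2$ has trivial Hopf invariant in $\pi_9(S^7)$. The Hopf invariant of $J\mu$ is $\eta^2\neq0$, so $z$ does not come from the bottom cell.

Now $D_2S^4=\Sigma^4(P^\infty/P^3)$ has no integral homology in degree $10$. In the Atiyah--Hirzebruch spectral sequence, $z$ must therefore be detected by the generator of $H_9(D_2S^4;\pi_1^s)=\ZZ/2$. Let $y$ generate $H^4(Y)$. The image of $z$ in $\pi_{10}^s(D_2Y)$ is represented by a class in $H_9(D_2Y;\pi_1^s)$ on which $w\Gamma y$ takes the value $1$.

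The only differential which could hit this class is
$$d_2:H_{11}(D_2Y;\ZZ)\to H_9(D_2Y;\FF_2),$$
and this is reduction mod $2$ followed by the dual of $\Sq^2$. By Lemma \ref{squares}(b), $\Sq^2(w\Gamma y)$ is in the image of $\Sq^1$, so it vanishes on integral classes. Thus $w\Gamma y$ vanishes on the image of $d_2$, and the image of $z$ in $\pi_{10}^s(D_2Y)$ is nonzero.

By Proposition \ref{desuspend}, $H$ vanishes on $\pi_{10}^s(Y)$. So $\Delta$ is injective on $\pi_{10}^s(D_2Y)$, and the lemma follows by naturality.
\end{proof}

\begin{prop}\label{normal}
The normal structure of any embedding $N\to\RR^{10}$ is isomorphic to $\xi_0$.
\end{prop}

\begin{proof}
Otherwise it is isomorphic to $\xi_1$, by Lemma \ref{two}. The collapse map of the embedding, followed by the map of Thom spaces covering the pinch map, is a map
$$S^{10}\to\Th(\xi_1)\to\Sigma^3M\cup_{i\circ J\mu}e^{10}.$$
It has degree $\pm1$ on the cell $e^{10}$. By the relative Hurewicz theorem, the attaching map $i\circ J\mu$ is null in $\Sigma^3M$. This contradicts Lemma \ref{jmu}.
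\end{proof}

\begin{rem}
Double points cannot exclude $\xi_0$. The double point class of an immersion $N\to\RR^{10}$ with this normal structure is $\pm H(\alpha)\in\pi_{10}^s(D_2\Sigma^3M)$, and it vanishes by Proposition \ref{desuspend}.
\end{rem}

\section{Cubic obstructions}\label{cubic}

We now prove Theorem \ref{nonembedding}. Suppose that $N$ is embedded in $\RR^{10}\subset S^{10}$. Let $D$ be a closed tubular neighborhood, let $C$ be the closure of its complement, and put $Z=\partial D=\partial C$. The standard framing of $S^{10}$ frames $D$, $C$ and $Z$. By Proposition \ref{normal}, $D$ is the disc bundle of $L\oplus\e^3$, with the framing given by the normal structure $\xi_0$.

The last coordinate gives a section of the sphere bundle $Z\to N$. Collapsing this section gives a map
$$k:Z\to\Th(L\oplus\e^2)=\Sigma^2M.$$
The complement of the section is the total space of $L\oplus\e^2$, which is $(M-\mathrm{pt})\times\RR^2$ with its product framing. Therefore
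\begin{equation}\label{zclass}
[Z,k]=\pm\alpha\quad\text{in }\pi_9^s(\Sigma^2M).
\end{equation}
The section also gives a splitting
$$H^*(Z)=H^*(N)\oplus k^*\widetilde H^*(\Sigma^2M).$$
Let $u\in H^3(Z)$ be the pullback of the generator of $H^3(\Sigma^2M)$. Then $u^2=0$ and $\Sq^2u=0$.

\begin{lem}\label{lift}
There is a map $\phi:C\to K$ such that $\phi^*\iota$ restricts to $u$ on $Z$.
\end{lem}

\begin{proof}
By the Mayer--Vietoris sequence, $H^n(N)\oplus H^n(C)\to H^n(Z)$ is an isomorphism for $0<n<9$. So $H^3(C)$ is generated by a class $y$ with $y|_Z=u+\lambda x^3$ for some $\lambda\in\FF_2$. Then $y^2|_Z=\lambda x^6$ lies in the image of both summands, which forces $\lambda=0$. Now $\Sq^2y$ restricts to $\Sq^2u=0$. Hence $\Sq^2y=0$, and $y$ lifts to $K$.
\end{proof}

\begin{lem}\label{compare}
There is a map $\psi:\Sigma^2M\to K$ with $\psi^*\iota\neq0$ such that $[Z,\phi|_Z]=[Z,\psi k]$.
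\end{lem}

\begin{proof}
Choose any $\psi$ with $\psi^*\iota\neq0$. The maps $\phi|_Z$ and $\psi k$ both lift $u$. Up to homotopy, they therefore differ by the action of a map $g:Z\to K_4$, that is, of a class in $H^4(Z)$. We absorb the component of $g$ in $k^*H^4(\Sigma^2M)$ into the choice of $\psi$. Then $g$ is pulled back from $N$, and $\phi|_Z$ is homotopic to
$$Z\xrightarrow{(\psi k,\,g)}K\times K_4\longrightarrow K,$$
where the second map is the principal action.

Consider the class $[Z,(\psi k,g)]$ in
$$\pi_9^s(K\times K_4)=\pi_9^s(K)\oplus\pi_9^s(K_4)\oplus\pi_9^s(K\wedge K_4).$$
Its first component is $[Z,\psi k]$. Its second component vanishes, because $g$ extends over the framed manifold $D$. The third summand is zero by Lemma \ref{vanishing}. Since the action restricts to the identity on $K$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonembedding}]
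The map $\phi|_Z$ extends over the framed manifold $C$, so $[Z,\phi|_Z]=0$. By Lemma \ref{compare} and \eqref{zclass}, we get $\psi_*\alpha=0$. This contradicts Theorem \ref{value}.
\end{proof}

\section{An embedding of $P^7$}\label{surgery}

It remains to turn Proposition \ref{desuspend} into an embedding. The following is a case of Browder's embedding theorem \cite{bro}. We include a proof, since our manifold is not simply connected.

\begin{prop}\label{browder}
Let $A$ be a closed connected framed $7$-manifold. If its fundamental class in $\pi_7^s(A_+)$ is the stable class of a map $\gamma:S^{10}\to\Sigma^3A_+$, then $A$ embeds smoothly in $\RR^{11}$.
\end{prop}

\begin{proof}
Let $B=\Sigma^3A_+\cup_\gamma e^{11}$, which is simply connected. Frame $A\times S^3$ as the boundary of $A\times D^4$, and let
$$k:A\times S^3\to\Sigma^3A_+\subset B$$
collapse $A\times\mathrm{pt}$. The class $[A\times S^3,k]$ is, up to sign, the image of $\gamma$ in $\pi_{10}^s(B)$, and so it vanishes. Also $A\times S^3$ is a framed boundary. Hence it bounds a framed $11$-manifold $C$ over which $k$ extends to a map $f:C\to B$. After framed surgeries below the middle dimension in the interior of $C$, we may assume that $f$ is $5$-connected.

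Form the closed framed manifold $X=(A\times D^4)\cup C$. It is simply connected by van Kampen's theorem. Let $X'$ be the homotopy pushout of $A\times D^4\leftarrow A\times S^3\to B$. The map
$$H_n(A\times S^3;\ZZ)\to H_n(A;\ZZ)\oplus H_n(B;\ZZ)$$
is an isomorphism for $0<n\leq9$, so $X'$ has no reduced integral homology in degrees at most $9$. By excision, $H_*(X',X;\ZZ)\cong H_*(B,C;\ZZ)$. It follows that $X$ is $4$-connected, and that the boundary map
$$\pi_6(B,C)\cong H_6(B,C;\ZZ)\to H_5(X;\ZZ)$$
is onto. In particular:
\begin{equation}\label{star}
\text{every class in $H_5(X;\ZZ)$ is represented by a sphere in the interior of $C$.}
\end{equation}

By Kervaire and Milnor \cite[Theorem 6.6]{km}, a closed framed $4$-connected $11$-manifold can be turned into a homotopy sphere by a finite sequence of framed surgeries on embedded $5$-spheres. Homologous embedded $5$-spheres in such a manifold are isotopic \cite{hae}. By \eqref{star} and general position, the first surgery can therefore be performed in the interior of $C$.

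Property \eqref{star} persists after this surgery. Indeed, the new group $H_5$ is generated by the meridian of the surgery sphere and by spheres representing the old classes. The latter can be moved off the surgery sphere within $C$, by general position. So all the surgeries can be performed away from $A\times D^4$, and $A$ embeds in a homotopy $11$-sphere. The complement of a point in that sphere is diffeomorphic to $\RR^{11}$, by the $h$-cobordism theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
We have $\Sigma^3M_+\simeq\Sigma^3M\vee S^3$, and correspondingly $\pi_7^s(M_+)=\pi_7^s(M)\oplus\pi_7^s$. Since $J:\pi_7O\to\pi_7^s$ is onto, we can change the framing of $M$ inside a disc so that its fundamental class has zero component in $\pi_7^s$. The other component comes from $\pi_{10}(\Sigma^3M)$, by Proposition \ref{desuspend}. Now Proposition \ref{browder} applies with $A=M$.
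\end{proof}

\end{document}
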